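# When is the winding of toroidal dimers a discrete Gaussian?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boutillier and de Tilière proved that the winding of uniform dimers on a large honeycomb torus converges to a discrete Gaussian. We give a necessary and sufficient condition for this conclusion that applies to arbitrary sequences of weighted bipartite graphs on the torus. We deduce that the limit law holds for most magnetic fields if and only if the limiting free energy solves a Monge–Ampère equation. This proves the law under arbitrary weak disorder, and for macroscopically varying weights with a curved limit shape. We also obtain the optimal rate of convergence for periodic graphs, and a rate for all bipartite isoradial graphs.

## 1. Introduction

### 1.1. Setting

A *model* is a finite bipartite graph with positive edge weights, cellularly embedded in $\mathbb T=\mathbb R^2/\mathbb Z^2$. The *winding* of a perfect matching $M$ is the homology class of $M\ominus M_0$, where $M_0$ is a reference matching and $M$ is oriented from white to black. We assume that the possible windings are not collinear. We may translate all windings by a common integer vector.

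Let $c(\alpha)$ be the total weight of matchings of winding $\alpha\in\mathbb Z^2$, and let $\Pi$ be the convex hull of the support of $c$. For a *magnetic field* $B\in\mathbb R^2$, put
$$Z(B)=\sum_\alpha c(\alpha)e^{\alpha\cdot B},\qquad \mu^B(\alpha)=\frac{c(\alpha)e^{\alpha\cdot B}}{Z(B)},\qquad \mu=\mu^0 .$$
Each $\mu^B$ is the winding law of the same graph with modified weights.

Kasteleyn's characteristic polynomial, in logarithmic coordinates $\zeta=B+i\theta\in\mathbb C^2$, is
$$P(\zeta)=\sum_\alpha \chi(\alpha)c(\alpha)e^{\alpha\cdot\zeta},\qquad \chi(\alpha)=(-1)^{\alpha_1+\alpha_2+\alpha_1\alpha_2}.$$
Its *amoeba* and *Ronkin function* are
$$\mathcal A=\{\operatorname{Re}\zeta:P(\zeta)=0\},\qquad N(B)=\frac1{4\pi^2}\int_{[0,2\pi]^2}\log|P(B+i\theta)|\,d\theta .$$

Let $\mathcal H$ be the set of symmetric positive definite $2\times2$ matrices of determinant $1$. For $H\in\mathcal H$ and $m\in\mathbb R^2$, define a probability measure on $\mathbb Z^2$ by
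$$\gamma_{H,m}(\alpha)\propto\exp\Big(-\frac\pi2(\alpha-m)\cdot H^{-1}(\alpha-m)\Big).$$
Each $H\in\mathcal H$ equals $H_\tau$ for a unique $\tau$ in the upper half-plane, where
$$\alpha\cdot H_\tau^{-1}\alpha=\frac{|\alpha_1+\tau\alpha_2|^2}{\operatorname{Im}\tau},\qquad B\cdot H_\tau B=\frac{|B_2-\tau B_1|^2}{\operatorname{Im}\tau}.$$
We write $D(B,R)$ for a disc, $D_R=D(0,R)$, $J(x,y)=(-y,x)$, and $|\cdot|$ for the area of a set.

### 1.2. Known results

Boutillier and de Tilière [BT] proved $\mu\to\gamma_{H_{i\rho},0}$ for rectangular tori of the uniform honeycomb lattice. The strongest extensions I know are the following.

- Kenyon, Sun and Wilson [KSW] treat large, well-shaped covers of any fixed model in the liquid phase, which settles the conjecture of [BT]. Their partition function asymptotics have error $o(1)$, and their underlying determinant estimate has error exponent $2/5$.
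- Dubédat [D] treats Temperleyan isoradial graphs. Dubédat and Gheissari [DG] treat Temperleyan graphs whose random walk converges to Brownian motion; see also [BLR].
- Basok [Ba] treats graphs with sufficiently regular t-embeddings, on surfaces of any genus.

Each gives a sufficient condition that rests on periodicity, on Temperley's bijection, or on a regular embedding. With curved limit shapes, discrete Gaussians are known for particular planar domains [BN, BGG].

### 1.3. New results

The first theorem makes no assumption on the graphs or the weights.

**Theorem 1 (criterion).** Consider any sequence of models.

(a) $\mu_n\to\gamma_{H,m}$ if and only if $\nabla N_n(B)\to m+HB/\pi$ locally uniformly.

(b) Every subsequence of $(\mu_n)$ has a further subsequence converging to some $\gamma_{H,m}$ if and only if both of the following hold:

- $\sup_n\sum_\alpha\mu_n(\alpha)e^{\delta|\alpha|}<\infty$ for some $\delta>0$;
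- $|D_R\setminus\mathcal A_n|\to0$ for every $R$.

The second theorem says that the leading order of the free energy already decides the law of the fluctuations. Given $L_n\to\infty$, an open set $U\subset\mathbb R^2$ and a continuous map $H:U\to\mathcal H$, we say that *the Gaussian law holds on $U$ with matrix $H$* if
$$\inf_m d_{TV}\big(\mu_n^{L_nb},\gamma_{H(b),m}\big)\to0$$
in Lebesgue measure, as a function of $b$, on compact subsets of $U$.

**Theorem 2 (from free energy to fluctuations).** Suppose that $\operatorname{diam}\Pi_n=o(L_n^2)$ and that, for some affine functions $\ell_n$,
$$L_n^{-2}\log Z_n(L_nb)-\ell_n(b)\to F(b)\qquad(b\in U).$$
Then the Gaussian law holds on $U$ with some matrix if and only if $F$ is smooth and $\det\nabla^2F=\pi^{-2}$. In that case it holds with $H=\pi\nabla^2F$.

For the applications, fix a model $G_*$ and integer matrices $E_n$ with $E_n/n\to E$ and $\det E>0$. Let $G_n$ be the cover of $G_*$ with period lattice $E_n\mathbb Z^2$, drawn on $\mathbb T$ by means of $E_n^{-1}$. Take $L_n=n$. A *weak disorder* is any family of real numbers $\xi_n(e)$, indexed by the edges of $G_n$, such that
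$$\sum_e|\xi_n(e)|=o(n^2).$$
Examples are bounded noise whose amplitude tends to zero arbitrarily slowly, and $o(n^2)$ bounded defects in arbitrary positions.

For the honeycomb lattice, let $e_0,e_1,e_2$ be the white-to-black edge vectors, with $e_1-e_0=(1,0)$ and $e_2-e_0=(0,1)$. Dimer densities $p_i\ge0$ with sum $1$ have flow and surface tension
$$j=(\det E)E^{-1}\sum_i p_ie_i,\qquad \sigma(j)=\frac{\det E}{\pi}\sum_i\int_0^{\pi p_i}\log(2\sin t)\,dt .$$
The possible flows form a triangle. For smooth $a:\mathbb T\to\mathbb R^2$, let
$$F(b)=\max_j\int_{\mathbb T}\big((a+b)\cdot j-\sigma(j)\big),\tag{1}$$
where $j$ ranges over divergence-free fields with values in this triangle. Call $b$ *liquid* if there is a smooth maximiser $j_b$ with values in the open triangle.

**Theorem 3 (disorder and curved limit shapes).** Let $\xi_n$ be any weak disorder.

(a) For any $G_*$, multiply the weights of $G_n$ by $e^{\xi_n(e)}$. The Gaussian law holds on $E^{T}\operatorname{int}\mathcal A_*$, with matrix $\pi\nabla_b^2\big[(\det E)N_*(E^{-T}b)\big]$.

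(b) On the honeycomb graph $G_n$, give the edge $e$ the weight
$$\exp\big(n\,a(x_e)\cdot\vec e+\xi_n(e)\big),$$
where $x_e\in\mathbb T$ is its white end and $\vec e$ is its white-to-black vector in $\mathbb T$. The set of liquid $b$ is open, and the Gaussian law holds on it with matrix $H_{\tau(b)}$. Here $\tau(b)$ is the conformal modulus of the marked torus $\mathbb T$ with the metric $\nabla^2\sigma(j_b(x))$.

Up to gauge equivalence and weak disorder, part (b) covers any three smooth positive weight functions for the three edge directions. Every smooth divergence-free field $j$ with values in the open triangle occurs: take $a=\nabla\sigma(j)$ and $b=0$. The conformal structure is the one predicted by Kenyon and Okounkov [KO2].

When the amoeba contains a large disc, we get a rate and there are no exceptional fields.

**Theorem 4 (rates).**

(a) For any model with $D_R\subset\mathcal A$, put $H=\pi\nabla^2N(0)$ and $m=\nabla N(0)$. Then $d_{TV}(\mu,\gamma_{H,m})\le C/R$, where $C$ depends only on a bound for $\|H\|$.

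(b) If $0\in\operatorname{int}\mathcal A_*$, this distance is $O(1/n)$ for the unperturbed covers $G_n$. For the uniform honeycomb lattice it is of order exactly $1/n$.

(c) Let $G$ be any bipartite isoradial graph of radius $\delta$ on $\mathbb C/(\mathbb Z+\tau\mathbb Z)$, with critical weights. Then $d_{TV}(\mu,\gamma_{H_\tau,m})\le C(\tau)\delta$ for $m=\nabla N(0)$. No bound on the angles and no Temperleyan structure is needed.

These results concern the winding only. Unlike [D, BLR, Ba], they say nothing about the rest of the height field.

The idea of the proofs is that $N$ solves a Monge–Ampère equation on the amoeba. If the amoeba fills the plane, Jörgens' theorem forces $N$ to become quadratic. We show that $N$ determines the winding law in a stable way.

## 2. Results used

For a convex function $f$, let $\mathrm{MA}(f)(S)=|\partial f(S)|$ be its Monge–Ampère measure, and let $f^*$ be its Legendre transform.

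Kenyon, Okounkov and Sheffield [KOS, Theorem 5.1] proved that $P=0$ is a possibly singular Harnack curve; see also [KO1]. We use two standard consequences [PR, MR, Pa, KOS].

**(H1)** The function $N$ is convex and $C^1$. There is $\theta_0\in\pi\mathbb Z^2$ such that the zeros of $P$ are the points $B+i\theta$ with
$$B\in\mathcal A,\qquad\theta\equiv\theta_0\pm\pi J\nabla N(B)\pmod{2\pi\mathbb Z^2}.$$

**(H2)** $\mathrm{MA}(N)=\pi^{-2}\mathbf 1_{\mathcal A}\,dB$, and $|\partial\mathcal A|=0$.

The formula in (H1) is the integrated form of [MR, Lemma 2]. The constant of integration lies in $\pi\mathbb Z^2$ because, over $\partial\mathcal A$, the curve is real and $\nabla N$ is integral.

We also use the following classical facts. For the first two, see [Fi].

**(C1)** Monge–Ampère measures converge weakly under locally uniform convergence. If $\mathrm{MA}(f)\ge\mathrm{MA}(g)$ in a bounded convex domain and $f\le g$ on its boundary, then $f\le g$ inside.

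**(C2)** A convex function on a planar domain with $\mathrm{MA}(f)=\pi^{-2}dB$ is smooth. If the domain is $\mathbb R^2$, then $f$ is quadratic (Jörgens).

**(C3)** If holomorphic functions $f_n$ converge locally uniformly on a domain to $f\not\equiv0$, then $\log|f_n|\to\log|f|$ in $L^1_{loc}$. For convex functions, $L^1_{loc}$ convergence implies locally uniform convergence. The gradients also converge locally uniformly if the limit is $C^1$.

## 3. Three lemmas

Put
$$\Theta_H(\zeta)=\sum_\alpha\chi(\alpha)\exp\Big(-\frac\pi2\alpha\cdot H^{-1}\alpha+\alpha\cdot\zeta\Big).$$
The signed generating function of $\gamma_{H,m}$ is a positive multiple of $\Theta_H(\zeta+\pi H^{-1}m)$. The first lemma is a form of the bosonization identity; compare [BT, Proposition 9] and [KSW].

**Lemma 5.** The zeros of $\Theta_H$ are given by $\theta\equiv\pm JHB \pmod{2\pi\mathbb Z^2}$. Its Ronkin function is $B\cdot HB/(2\pi)+\text{const}$.

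*Proof.* Write $H=H_\tau$, $\tau=s+it$ and $\zeta=(x,y)$. Poisson summation in $\alpha_1$ gives
$$\Theta_H=\sqrt{2t}\,e^{tx^2/2\pi}\sum_{l+r\text{ odd}}(-1)^l\exp\Big(-\frac{\pi t}2(l^2+r^2)-i\pi slr+l(y-sx)+itrx\Big).$$
Substitute $l=p+q$ and $r=q-p$, with $p,q\in\mathbb Z+\frac12$. This yields
$$\Theta_H=\sqrt{2t}\,e^{tx^2/2\pi}\,\vartheta_\tau(y-\tau x)\,\vartheta_{-\bar\tau}(y-\bar\tau x),\qquad \vartheta_\tau(v)=\sum_{p\in\mathbb Z+1/2}e^{i\pi\tau p^2+p(v+i\pi)}.\tag{2}$$
The odd theta function $\vartheta_\tau$ has simple zeros exactly on the lattice $2\pi i(\mathbb Z+\tau\mathbb Z)$. The equations $y=\tau x$ and $y=\bar\tau x$ read $\theta=JHB$ and $\theta=-JHB$. This proves the first claim.

The function $\log|\vartheta_\tau(v)|-(\operatorname{Re}v)^2/(4\pi t)$ is periodic under that lattice. Its average over $\theta$, at $v=y-\tau x$, is therefore independent of $B$. The same holds for the other factor. The remaining terms of $\log|\Theta_H|$ are, up to a constant,
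$$\frac{t(B_1^2-\theta_1^2)}{2\pi}+\sum_\pm\frac{(B_2-sB_1\pm t\theta_1)^2}{4\pi t}=\frac{B\cdot HB}{2\pi}.\qquad\square$$

The second lemma turns local control of $N$ into global control.

**Lemma 6.** Suppose that $|N^*|\le M$ on the closed disc of radius $k$ about $p$, and that $|p|\le M$. Then
$$|\nabla N(B)|\le C(k,M)\,e^{5|B|/k}\qquad\text{for all }B .$$

*Proof.* The domain of $N^*$ is $\Pi$. For Borel $S\subset\operatorname{int}\Pi$, the map $\nabla N$ sends $\partial N^*(S)$ onto $S$. So (H2) gives $\mathrm{MA}(N^*)\ge\pi^2\,d\alpha$ on $\operatorname{int}\Pi$.

Fix a unit vector $e$. The function $\lambda(r)=(N^*(p+re)-N^*(p))/r$ is nondecreasing. Suppose that $\lambda(2r)<\infty$, and put
$$v(\alpha)=N^*(\alpha)-N^*(p)-\lambda(2r)\,(\alpha-p)\cdot e .$$
Then $v\le2M$ at the three points $p\pm kJe$ and $p+2re$, hence on the triangle they span.

The interior of this triangle contains the ellipse centred at $p+re$ with semi-axes $r/2$ along $e$ and $k/4$ along $Je$. In coordinates $(x,y)$ along these axes, the function
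$$q=2M+\frac{\pi rk}{16}\Big(\frac{4x^2}{r^2}+\frac{16y^2}{k^2}-1\Big)$$
has $\det\nabla^2q=\pi^2$ and equals $2M$ on the boundary of the ellipse. By (C1), $v\le q$ at the centre. That is,
$$\lambda(2r)-\lambda(r)\ge\frac{\pi k}{16}-\frac{2M}r .$$
The right side is at least $k/6$ for $r\ge r_0:=\max(1,k,70M/k)$. Also $\lambda(r_0)\ge-2M/k$. Iterating, and using $6\log2<5$, we get
$$\lambda(r)\ge\frac k5\log r-C\qquad(r\ge r_0).$$
Finally, if $\nabla N(B)=p+re$, then $B\in\partial N^*(p+re)$, so $|B|\ge B\cdot e\ge\lambda(r)$. $\square$

The third lemma uses the usual switching of double-dimer loops.

**Lemma 7.** If $\mu_n\to\gamma_{H,m}$, then for each $K$ we have $\mu_n(\alpha)\le C_Ke^{-K|\alpha|}$ for all $\alpha$ and all large $n$.

*Proof.* We first show that in any model
$$c(\alpha)c(\alpha')\le c\big(\tfrac{\alpha+\alpha'}2\big)^2\qquad\text{if }\alpha\equiv\alpha'\pmod 2.\tag{3}$$
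We may assume $\alpha\ne\alpha'$. Group ordered pairs of matchings by their superposition. Within a group, the total weight and the sum of the two windings are constant, and the pairs correspond to the orientations of the loops.

Consider a group that contributes to the left side. It has $r\ge1$ noncontractible loops, which share one primitive class $\pm\beta$. The number of pairs with winding difference $(2i-r)\beta$ is proportional to $\binom ri$. Since $\alpha-\alpha'\in2\mathbb Z^2$, the number $r$ is even. Now $\binom ri\le\binom r{r/2}$ proves (3).

Choose $\eta>0$ with $\mu_n\ge\eta$ on $\{0,1\}^2$ for large $n$, and put
$$s_n(r)=\eta^{-1}\sup_{|\alpha|\ge r-2}\mu_n(\alpha).$$
Taking $\alpha'\in\{0,1\}^2$ in (3) gives $s_n(2r)\le s_n(r)^2$. Since $\mu_n$ converges uniformly to a law with Gaussian tails, there is $r>0$ with $s_n(r)\le e^{-2Kr}$ for large $n$. Iteration and monotonicity give $s_n(t)\le e^{-Kt}$ for all $t\ge r$. $\square$

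## 4. The Ronkin function determines the law stably

**Proposition 8.** Let $(H,m)$ range over a compact set, and let $K>0$. There are $\varepsilon_0,C>0$ with the following property. If $0<\varepsilon\le\varepsilon_0$ and a model satisfies
$$|\nabla N(B)-m-HB/\pi|\le\varepsilon e^{|B|/4}\qquad\text{for }|B|\le8\log(1/\varepsilon),\tag{4}$$
then $|\mu(\alpha)-\gamma_{H,m}(\alpha)|\le C\varepsilon e^{-K|\alpha|}$ for all $\alpha$.

*Proof.* **Step 1: a global bound.** Scale the weights so that $N(0)=0$. For a large fixed $R_0$ and small $\varepsilon$, (4) shows that $\nabla N$ is bounded on $D_{R_0}$ and that its radial component exceeds $40$ on $\partial D_{R_0}$. For $|\alpha|\le40$, the supremum defining $N^*(\alpha)$ is therefore attained in $D_{R_0}$, and $|N^*(\alpha)|\le C$.

Lemma 6 gives $|\nabla N(B)|\le Ce^{|B|/8}$. Hence the inequality in (4) holds for all $B$, with $C\varepsilon$ in place of $\varepsilon$.

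Put
$$f_0=\Theta_H,\qquad f_1(\zeta)=\lambda P(\zeta-\pi H^{-1}m+i\theta_0).$$
Let $N_0,N_1$ be their Ronkin functions, and choose $\lambda>0$ so that $N_1(0)=N_0(0)$. Then
$$|\nabla N_1-\nabla N_0|\le C\varepsilon e^{|B|/4},\qquad \Delta N_1\big(D(B,1)\big)\le Ce^{|B|/4}.\tag{5}$$
The second bound follows from the first by testing the positive measure $\Delta N_1$ against a cutoff function.

Both $f_0$ and $f_1$ have real coefficients. By (H1) and Lemma 5, the zeros of $f_j$ lie on $\theta\equiv\pm\varphi_j(B)$, where $\varphi_j=\pi J\nabla N_j$.

**Step 2: an exact formula.** The function $u_j=\log|f_j|$ is even in $\theta$. For $k\in\mathbb Z^2$, let $u_{j,k}(B)$ be the average of $u_j\cos(k\cdot\theta)$ over $\theta$. Thus $u_{j,0}=N_j$.

The Laplacian of $u_j$ in $\mathbb R^4$ is a positive measure carried by the zeros of $f_j$. On that set, $\cos(k\cdot\theta)=\cos(k\cdot\varphi_j(B))$. Testing against functions $\psi(B)\cos(k\cdot\theta)$ therefore gives
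$$(\Delta-|k|^2)u_{j,k}=\cos(k\cdot\varphi_j)\,\Delta N_j .$$
Both sides are tempered distributions. Indeed, $|u_{j,k}|\le2\sup_\theta u_j^+-N_j$, which grows at most quadratically. For $k\ne0$ it follows that
$$u_{j,k}=-g_k*\big(\cos(k\cdot\varphi_j)\,\Delta N_j\big),\qquad g_k(B)=\frac1{2\pi}K_0(|k||B|),\tag{6}$$
where $K_0$ is the modified Bessel function. We have $0<g_k\le g_{(1,0)}$, and $g_{(1,0)}$ is integrable and is $O(e^{-|B|})$ at infinity.

**Step 3: comparison of the smoothed logarithms.** Let $\kappa$ be a smooth radial probability density on $\mathbb R^4$, supported in a ball of radius $r\le1$. Put $\kappa_k(B)=\int\kappa(B,\theta)e^{-ik\cdot\theta}d\theta$. Then
$$\kappa*u_j=\sum_k e^{ik\cdot\theta}\,\kappa_k*u_{j,k}.$$
For $k\ne0$ we have $\|\kappa_k\|_{C^1}\le C_r|k|^{-4}$. So $\Gamma_k=\kappa_k*g_k$ satisfies
$$|\Gamma_k|+|\nabla\Gamma_k|\le C_r|k|^{-4}e^{-|B|}.$$
By (6),
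$$\kappa_k*(u_{0,k}-u_{1,k})=\Gamma_k*\big[(\cos(k\cdot\varphi_1)-\cos(k\cdot\varphi_0))\,\Delta N_1\big]+\Gamma_k*\big[\cos(k\cdot\varphi_0)\,\Delta(N_1-N_0)\big].$$
For bounded $B$, the first term is $O_r(\varepsilon|k|^{-3})$ by (5). So is the second, after one integration by parts, because $\varphi_0$ is linear. The mode $k=0$ contributes $O(\varepsilon)$. Summing over $k$ gives
$$\kappa*(u_1-u_0)=O_r(\varepsilon)\quad\text{on compact sets.}\tag{7}$$

**Step 4: removing the smoothing.** Fix $K'>0$, and let $V$ be the zero set of $f_0$. Each point of the compact set
$$X=\{|B|\le K',\ \theta\in[0,2\pi]^2\}$$
is the centre of a complex disc whose boundary circle avoids $V$. Small translates of that disc have the same property. By compactness and the maximum principle, there is a compact set $Y\subset\mathbb C^2\setminus V$ such that $\sup_X|f|\le\sup_Y|f|$ for every entire $f$.

Since $\mathbb C^2\setminus V$ is connected, $Y$ lies in a bounded connected open set $\Omega$ with $\operatorname{dist}(\Omega,V)>2r$ for some $r\in(0,1]$. The same $Y,\Omega,r$ serve for all nearby $H$, so the constants below are uniform.

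By (5), the zeros of $f_1$ in a bounded region lie within $C\varepsilon$ of $V$. For small $\varepsilon$, both $u_0$ and $u_1$ are therefore harmonic within distance $r$ of $\Omega$. The mean value property and (7) give $\log|f_1/f_0|=O(\varepsilon)$ on $\Omega$.

By interior gradient estimates and the Cauchy–Riemann equations, $f_1/f_0=\omega+O(\varepsilon)$ on $Y$, for a constant $\omega$ with $|\omega|=1$. Hence $f_1-\omega f_0=O(\varepsilon)$ on $Y$, and so on $X$.

Apply Cauchy's coefficient estimate and compare absolute values of coefficients:
$$\Big|\lambda c(\alpha)e^{-\pi\alpha\cdot H^{-1}m}-e^{-\frac\pi2\alpha\cdot H^{-1}\alpha}\Big|\le C\varepsilon e^{-K'|\alpha|}.$$
Take $K'\ge K+\pi|H^{-1}m|$, multiply by $e^{\pi\alpha\cdot H^{-1}m}$, and normalise. $\square$

## 5. Proof of Theorem 1

Normalise so that $Z_n(0)=1$.

**(a)** If the gradients converge, then for each fixed $\varepsilon$, (4) holds for large $n$. Proposition 8 gives $\mu_n\to\gamma_{H,m}$.

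Conversely, suppose that $\mu_n\to\gamma_{H,m}$. By Lemma 7, $P_n$ converges locally uniformly on $\mathbb C^2$ to a positive multiple of $\Theta_H(\zeta+\pi H^{-1}m)$. Lemma 5 and (C3) give the convergence of the gradients.

**(b), necessity.** Take a subsequence converging to some $\gamma_{H,m}$. Along it, Lemma 7 bounds all exponential moments. By (a), (H2) and (C1), $\mathbf 1_{\mathcal A_n}dB\to dB$ weakly, so $|D_R\setminus\mathcal A_n|\to0$. Every subsequence contains such a subsequence, so both conditions hold for the whole sequence.

**(b), sufficiency.** The functions $P_n$ are uniformly bounded on $\{|B|<\delta\}$, and the laws $\mu_n$ are tight. So any subsequence has a further subsequence along which $P_n$ converges there to a nonzero function. By (C3), $N_n$ and $\nabla N_n$ are then uniformly bounded on $D_{\delta/2}$.

The sets $S_n=\nabla N_n(D_{\delta/2})$ are uniformly bounded. By (H2), their areas $\pi^{-2}|\mathcal A_n\cap D_{\delta/2}|$ are bounded below for large $n$. Their convex hulls therefore contain discs of a fixed radius.

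The identity $N_n^*(\nabla N_n(B))=B\cdot\nabla N_n(B)-N_n(B)$ bounds $N_n^*$ above on $S_n$, hence on its convex hull. Also $N_n^*\ge-N_n(0)$. By Lemma 6, the functions $N_n$ are locally uniformly bounded on all of $\mathbb R^2$.

Extract a locally uniform limit. By (H2), (C1) and the hypothesis, its Monge–Ampère measure is $\pi^{-2}dB$. By (C2), its gradient is $m+HB/\pi$ for some $m$ and some $H\in\mathcal H$. Now apply (a). $\square$

## 6. Proof of Theorem 2

Mahler's inequality [Ma] states that $Z(B)\le2^{d_1+d_2}e^{N(B)}$, where $d_1,d_2$ are the widths of $\Pi$ in the coordinate directions. Since also $|P|\le Z$,
$$0\le\log Z-N\le(2\log2)\operatorname{diam}\Pi.\tag{8}$$
Write $L=L_n$. The convex functions $F_n(b)=L^{-2}N_n(Lb)-\ell_n(b)$ thus converge locally uniformly to $F$ on $U$. With $A_n=L^{-1}\operatorname{int}\mathcal A_n$, (H2) gives $\mathrm{MA}(F_n)=\pi^{-2}\mathbf 1_{A_n}db$.

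By (C1) and (C2), $F$ is a smooth solution of $\det\nabla^2F=\pi^{-2}$ if and only if
$$|Q\setminus A_n|\to0\quad\text{for every compact }Q\subset U.\tag{9}$$

**Sufficiency.** Assume (9) and put $S=\nabla^2F$. We first show that the Hessians converge strongly.

The positive matrix-valued measures $\nabla^2F_n$ converge weakly to $S\,db$. So for $0\le\psi\in C_c(U)$,
$$\int\psi\,\operatorname{tr}(S^{-1}\nabla^2F_n)\to2\int\psi\,db .$$
On $A_n$, the function $F_n$ is smooth, and $S^{-1}\nabla^2F_n$ has eigenvalues $\lambda_n\ge1$ and $1/\lambda_n$. Put $h_n=\lambda_n+\lambda_n^{-1}-2\ge0$. Using (9), we get
$$\int_{A_n}\psi\,h_n\,db+\int_{U\setminus A_n}\psi\,\operatorname{tr}(S^{-1}\nabla^2F_n)\to0 .$$
Both terms are nonnegative, and $\lambda_n-1\le h_n+\sqrt{h_n}$. Therefore
$$\nabla^2F_n\to S\,db\quad\text{in total variation on compact subsets of }U.\tag{10}$$

Let $v_{n,R}(b)$ be the total variation of the measure $\nabla^2N_n-S(b)\,dB$ on $D(Lb,R)$. Fix a compact $Q\subset U$ and a compact neighbourhood $Q'\subset U$ of it. Rescaling, Fubini's theorem and the continuity of $S$ give
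$$\int_Qv_{n,R}(b)\,db\le\pi R^2\,\|\nabla^2F_n-S\,db\|_{TV(Q')}+o(1),$$
which tends to $0$ by (10). So there are $R_n\to\infty$ and $Q_n\subset Q$ such that $|Q\setminus Q_n|\to0$ and $\sup_{Q_n}v_{n,R_n}\to0$.

Take any $b_n\in Q_n$ and put $m_n=\nabla N_n(Lb_n)$. Translate the windings so that $m_n\in[0,1]^2$, and pass to a subsequence with $b_n\to b$ and $m_n\to m$.

The tilted model has Ronkin function $N_n(Lb_n+\cdot)$, whose Hessian converges to $S(b)\,dB$ in total variation on every disc. By the Poincaré inequality, this function converges to $\frac12B\cdot S(b)B$ in $L^1_{loc}$, modulo affine functions. By (C3), its gradient converges locally uniformly to $m+S(b)B$. Theorem 1(a) now gives
$$d_{TV}\big(\mu_n^{Lb_n},\gamma_{\pi S(b_n),m_n}\big)\to0 .$$
The sequence $b_n\in Q_n$ was arbitrary, so this convergence is uniform on $Q_n$.

**Necessity.** Assume the Gaussian law, and let $Q\subset U$ be a closed disc. There are $Q_n\subset Q$ with $|Q\setminus Q_n|\to0$ on which the convergence is uniform. Apply Theorem 1(b) to the tilted and recentred models at arbitrary points $b_n\in Q_n$. It gives
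$$\sup_{b\in Q_n}|D(Lb,1)\setminus\mathcal A_n|\to0 .$$
Integrating over $b\in Q$ and using Fubini's theorem gives (9) on every smaller concentric disc. This suffices. $\square$

## 7. Proof of Theorem 3

We have $\operatorname{diam}\Pi_n=O(n)$. The disorder changes $\log Z_n$ by at most $\sum_e|\xi_n(e)|=o(n^2)$, uniformly in the field. By Theorem 2, it is enough to compute the free energy when $\xi_n=0$ and to check the Monge–Ampère equation.

**(a)** The characteristic polynomial of a cover is a product of translates of $P_*$ in imaginary directions [KOS, KSW]. Hence, up to a linear function,
$$N_n(B)=(\det E_n)\,N_*(E_n^{-T}B),\qquad\text{and}\qquad\mathcal A_n=E_n^T\mathcal A_*.\tag{11}$$
By (8), the limiting free energy is $(\det E)N_*(E^{-T}b)$. By (H2) and (C2), it is smooth with Hessian determinant $\pi^{-2}$ on $E^T\operatorname{int}\mathcal A_*$.

**(b) The free energy.** Let $j_M=n^{-1}\sum_{e\in M}\vec e\,\delta_{x_e}$. The sum $\sum_{e\in M}\vec e$ is the winding of $M$ plus a constant. So, up to an affine function of $b$, the quantity $n^{-2}\log Z_n(nb)$ equals
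$$n^{-2}\log\sum_M\exp\Big(n^2\int(a+b)\cdot dj_M\Big).$$
For liquid $b$ this converges to (1), by the variational principle of Cohn, Kenyon and Propp [CKP]; see [Go] for lozenges.

That principle concerns simply connected domains with converging rescaled boundary heights. It says that the number of height functions uniformly close to an admissible profile with flow $j$ is $\exp(-n^2\int\sigma(j)+o(n^2))$, as $n\to\infty$ and then the tolerance tends to $0$.

To apply it, cut the torus along two dual cycles of length $O(n)$. There are $e^{O(n)}$ height profiles on the cuts. By summation by parts, $\int(a+b)\cdot dj_M$ is, up to $o(1)$, a continuous functional of the rescaled height in the uniform norm. The dominant boundary profile, taken along a convergent subsequence, gives the upper bound. For the lower bound, use the boundary profile of matchings with $j_M\to j_b$. Such matchings are obtained by rounding the height function of $j_b$, after changing its rescaled periods by $o(1)$ to admissible values.

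**The Hessian of $F$.** For $E=I$, put $c_i=\cot\pi p_i$. Then
$$\nabla^2\sigma=\pi\begin{pmatrix}c_0+c_1&c_0\\c_0&c_0+c_2\end{pmatrix}.$$
This matrix is positive definite, with determinant $\pi^2(c_0c_1+c_0c_2+c_1c_2)=\pi^2$. The change of variables to general $E$ preserves both properties.

For liquid $b$, vary $j_b$ by smooth divergence-free fields. This gives $\nabla\sigma(j_b)=a+b+\nabla f_b$ for a smooth function $f_b$ on $\mathbb T$. Thus
$$\operatorname{div}\nabla\sigma^*(a+b+\nabla f_b)=0.\tag{12}$$
Conversely, by concavity, a solution of (12) whose flow $\nabla\sigma^*(a+b+\nabla f_b)$ stays in the open triangle gives the maximiser.

The linearisation of (12) is a multiple of $\operatorname{div}(W\nabla\cdot)$, where
$$W(x)=\pi\big(\nabla^2\sigma(j_b(x))\big)^{-1},\qquad\det W=1 .$$
This operator is an isomorphism from the mean-zero functions in $C^{2,1/2}$ to those in $C^{0,1/2}$. By the implicit function theorem and elliptic regularity, the liquid set is open and $f_b$ depends smoothly on $b$.

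Now $F(b)=\int\sigma^*(a+b+\nabla f_b)$, so $\nabla F(b)=\int j_b$. Put $H=\pi\nabla^2F(b)$. Differentiating once more gives
$$H\beta=\int WX_\beta ,$$
where $X_\beta$ is the unique curl-free field with mean $\beta$ and $\operatorname{div}(WX_\beta)=0$.

**The determinant.** We use the Keller–Dykhne duality from planar homogenisation. A symmetric $2\times2$ matrix satisfies $WJW=(\det W)J$. The field $X'=JWX_\beta$ is curl-free, and $WX'=JX_\beta$ is divergence-free. Hence $X'=X_{JH\beta}$. Averaging $WX'$ gives $HJH\beta=J\beta$, so $\det H=1$. Theorem 2 therefore applies.

Finally, $\beta\cdot H\beta=\int X_\beta\cdot WX_\beta$ is the Dirichlet energy, in the metric $W^{-1}$, of the harmonic one-form with periods $\beta$. This energy is conformally invariant. On $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ it equals $|\beta_2-\tau\beta_1|^2/\operatorname{Im}\tau$. Hence $H=H_{\tau(b)}$. $\square$

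**Remark.** Exceptional fields cannot be excluded from Theorem 3. Arbitrarily small $3\times3$-periodic perturbations of the uniform honeycomb weights can open a hole of the amoeba around $0$ [KOS, KO1]. If the perturbation tends to zero slowly enough, $\mathcal A_n$ misses $D_1$. Theorem 1 then rules out the Gaussian limit at $b=0$.

## 8. Proof of Theorem 4

**(a)** We quantify Nitsche's proof [Ni] of Jörgens' theorem. Translate the windings so that $m\in[0,1]^2$, and put
$$v(x)=\pi N(H^{-1/2}x)-\pi m\cdot H^{-1/2}x,\qquad R'=R\|H\|^{-1/2}.$$
On $D_{R'}$, the function $v$ is smooth and convex with $\det\nabla^2v=1$. Also $\nabla v(0)=0$ and $\nabla^2v(0)=I$.

The map $x\mapsto w=x+\nabla v(x)$ is a local diffeomorphism that does not decrease distances. So its image contains $D_{R'}$. The derivative of $x-\nabla v(x)$ with respect to $w$ is $(I-\nabla^2v)(I+\nabla^2v)^{-1}$. This matrix is symmetric and trace-free, with norm less than $1$.

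Identifying $\mathbb R^2$ with $\mathbb C$, the function $h(w)=\overline{x-\nabla v(x)}$ is therefore holomorphic on $D_{R'}$, with $|h'|<1$ and $h(0)=h'(0)=0$. The Schwarz lemma gives $|h(w)|\le|w|^2/(2R')$.

Since $2x=w+\overline{h(w)}$, we have $|w|\le4|x|$ whenever $|w|<R'$. By continuity along rays, this covers all $|x|<R'/4$, and there $|\nabla v(x)-x|\le8|x|^2/R'$. Thus
$$|\nabla N(B)-m-HB/\pi|\le C|B|^2/R\qquad(|B|\le R/C).$$
For large $R$, apply Proposition 8 with $\varepsilon$ a constant multiple of $1/R$. For bounded $R$ the claim is trivial.

**(b)** By (11), $\mathcal A_n$ contains a disc about $0$ of radius of order $n$, and $H_n=\pi\nabla^2N_n(0)$ converges to some $H$. The upper bound follows from (a).

For the lower bound, suppose that the distance is $o(1/n)$ along a subsequence. We may assume that the recentred $m_n$ converge to some $m$ and that $\theta_0$ is constant. Let $\Theta_n$ be the signed generating function of $\gamma_{H_n,m_n}$. The weighted bound of Proposition 8 and dominated convergence give
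$$P_n/Z_n(0)-\Theta_n=o(1/n)\quad\text{locally uniformly.}$$
Comparing the limiting zero sets shows that $\theta_0\equiv0$.

Fix $B$ with $m+HB/\pi\notin\mathbb Z^2$. At the limiting zero over $B$, exactly one factor of (2) vanishes, and its modulus is comparable to the distance in $\theta$ from that zero. Evaluating at the zero $B+i\pi J\nabla N_n(B)$ of $P_n$ therefore gives
$$\nabla N_n(B)-m_n-H_nB/\pi=o(1/n).$$
By (11) and Taylor's formula, all third derivatives of $N_*$ vanish at $0$.

This is false for the uniform honeycomb lattice. There, the Legendre transform of $N_*$ is $\sigma$ (with $E=I$, up to translation). Its cubic term at $p_i=\frac13$ is a nonzero multiple of $\sum_i(p_i-\frac13)^3=3\prod_i(p_i-\frac13)$.

**(c)** Isoradial means that each face is inscribed in a circle of radius $\delta$ whose centre lies inside the face. The critical weight of an edge is the length of its dual edge. The vertices and face centres form a rhombic tiling. The rhombus angles at the vertices, divided by $2\pi$, form a fractional perfect matching. Hence a perfect matching exists and $P\not\equiv0$.

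We use Kenyon's discrete exponentials [Ke], as in [KO1]. Orient the sides of the rhombi from white vertices to face centres, and from face centres to black vertices. Let $d_1,d_2$ be the left and right sides leaving $\mathsf w$ in the rhombus of an edge $\mathsf{wb}$. Then $\mathsf K(\mathsf w,\mathsf b)=d_1-d_2$ satisfies Kasteleyn's condition on every face [Ke]. So it is gauge equivalent to a real Kasteleyn matrix twisted by a unitary character.

For $|u|\le1/(2\delta)$, define $\ell_u$ on the vertices of the lifted tiling by the increment $-\log(1-ud)$ along each oriented side $d$. This is consistent around every rhombus. The identity
$$\frac{d_1-d_2}{(1-ud_1)(1-ud_2)}=\frac{d_1}{1-ud_1}-\frac{d_2}{1-ud_2}$$
telescopes around each white vertex, so $\mathsf Ke^{\ell_u}=0$. Let $\zeta(u)$ be the pair of periods of $\ell_u$ along $1$ and $\tau$. Then, for a fixed sign and a constant $\theta'\in\mathbb R^2$,
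$$P(\pm\zeta(u)+i\theta')=0.\tag{13}$$

Along a dual edge, the increment of $\ell_u$ is
$$\int_{d_2}^{d_1}\frac{u\,dz}{1-uz}=u(d_1-d_2)+O\big(\delta|u|^2|d_1-d_2|\big),$$
with an absolute constant.

The dual graph is a Delaunay tessellation, since its faces are cyclic polygons that contain their circumcentres. In a Delaunay triangulation, any two vertices are joined by a path of length at most $2.42$ times their distance [KG]. Replacing diagonals of faces by boundary paths along the shorter arc costs a factor of at most $\pi/2$. So the periods $1$ and $\tau$ are realised by dual paths of lengths at most $4$ and $4|\tau|$. Hence
$$\zeta(u)=u\,(1,\tau)+O_\tau(\delta|u|^2).$$

The map $u\mapsto\operatorname{Re}(u,u\tau)$ is a real linear isomorphism. By (13) and a degree argument, $\mathcal A\supset D_{c/\delta}$ for some $c=c(\tau)>0$. In particular, the windings are not collinear.

Moreover, (13) gives a branch of the zero set over $B=0$ with tangent direction $(1,\tau)$. By the proof of Lemma 5, this tangent plane is $\theta=JH_\tau B$. Comparing with (H1) gives $\pi\nabla^2N(0)=H_\tau$. Part (a) completes the proof. $\square$
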